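\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\D}{\mathrm d}
\newcommand{\E}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathscr C}
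\newcommand{\df}{\coloneqq}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Optimal preemptive scheduling of many-server networks]
{Optimal preemptive scheduling of critically loaded many-server networks with general service times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the long-run average (ergodic) scheduling problem in the Halfin--Whitt regime for preemptive multiclass queues with general service times and linear costs. The scheduler may know the service times exactly, partially, or not at all. Arrivals are renewal, customers may abandon, and service may be interrupted. We show that the diffusion-scaled optimal cost converges. The limit is the largest revenue that a stationary, non-anticipative price for servers can earn from the excess demand of an infinite-server system, subject to the condition that no customer prefers to wait. The result extends to multiclass networks with feedback, under a structural condition that is automatic for one station. In particular, it gives the exact leading term of the optimal mean waiting time of the $M/G/n$ queue in this regime.

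The limiting problem has no finite-dimensional state, so HJB equations and Foster--Lyapunov functions are replaced by other tools. The lower bound pairs a stationary weak limit with an arbitrary price. The upper bound plans a system without capacity constraints and executes the plan on a slowed clock.
\end{abstract}

\maketitle

\section{Introduction}

Scheduling in the Halfin--Whitt regime \cite{HW81} has been studied for more than twenty years. The discounted problem for a multiclass queue was related to a controlled diffusion in \cite{HZ04,AMR04}, and asymptotic optimality was proved in \cite{AMR04}. Parallel server systems are treated in \cite{Atar05}, optimality gaps in \cite{AG12}, and the ergodic problem in \cite{ABP15,AP19}. Our starting point is the work of Arapostathis, Pang and Zheng \cite{APZ}, which solves the discounted and ergodic problems for preemptive scheduling with renewal arrivals and service interruptions. All of these papers assume exponential service times. The limiting state is then a vector of customer counts, and the limiting problem is solved by a finite-dimensional HJB equation.

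Measured service times are often far from exponential \cite{Brown05}. For general service laws there are limit theorems under fixed disciplines \cite{PR00,Reed09,KR13}. The control problem is of a different nature, since the scheduler must decide which customers to interrupt on the basis of their attained service and of what it knows about their sizes. Already for one class this is the problem of optimal scheduling in the $M/G/n$ queue. The SRPT and Gittins policies are asymptotically optimal when $n$ is fixed and the load tends to one \cite{GSH18,SGH20}. Away from that limit the problem is open \cite{Grosof19}. Lower bounds are given in \cite{WG25}, and SRPT can be improved at every load \cite{GH25}. We know of no published result that identifies the optimal cost of preemptive scheduling with general service times in the Halfin--Whitt regime.

In this paper we identify this cost for a network of many-server stations. The route and the service times of a customer may be dependent, and they are revealed through an arbitrary filtration as the customer is served, in the spirit of the job model of \cite{SGH20}. Let $\beta$ be the scaled spare capacity. Let $\xi_t$ be the limiting fluctuation of the number of busy servers in the system where nobody waits. Theorem~\ref{T3.2} states that the optimal ergodic cost is $\sqrt n\,\varrho_*(\beta)+o(\sqrt n)$, where
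\begin{equation*}
\varrho_*(\beta)=\sup_p\,\Exp\bigl[p_0\cdot(\xi_0-\beta)\bigr]\,.
\end{equation*}
The supremum is over bounded, nonnegative, stationary adapted processes $p$ with the following property: if a server at station $j$ costs $p_{t,j}$ per unit time, then no customer, in any state, gains by waiting. For the $M/G/n$ queue with known sizes and unit cost, this property reads
\begin{equation*}
p_0\le 1+\Exp[p_x\mid\cF_0]\qquad\text{for all } 0<x<\operatorname{ess\,sup}S\,,
\end{equation*}
where $S$ is the service time (Corollary~\ref{C3.1}). For one station, slightly more than two moments of $S$ suffice. The formula also shows that the asymptotic equivalence of preemptive and nonpreemptive scheduling, proved in \cite{AMR04} for exponential service, can fail completely (Corollary~\ref{C3.2}).

For the lower bound we write the network as a perturbation of the infinite-server system, as Reed \cite{Reed09} did for the FCFS queue; the limiting noise is of the type found in \cite{KP97}. We then take a stationary weak limit, in the tradition of \cite{BG06,ABP15}, and test it against a price. The new difficulty is that, by interrupting very long jobs, a policy can move congestion arbitrarily far into the future. This congestion is lost in the weak limit. We show that it returns independently of the recent noise, so that a price sees only its mean. Prices that decouple the customers go back to Whittle \cite{Whittle88}, and adapted multipliers to Rockafellar and Wets \cite{RW76}. A Gaussian second-order problem for finite-horizon restless bandits appears in \cite{YWY24}.

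For the upper bound, duality supplies controls that violate the capacity constraint only slightly in the mean. We run such a control in a virtual system with no capacity constraint and slightly accelerated arrivals. The real system copies the virtual one, and slows all customers by a common factor whenever capacity is short. The lag between the two clocks is the content of a one-dimensional fluid queue, which we bound by a variant of Kingman's inequality \cite{Kingman62}. Emulation of a virtual system has been used for switched networks in \cite{SWZ14}. The remaining task is to make the violations not only rare but also short. It is carried out in Proposition~\ref{P5.1}.

\subsection{Organization of the paper}
Section~\ref{S2} describes the network and the admissible policies. Section~\ref{S3} introduces the limiting problem and states the main results. Section~\ref{S4} collects long-run average estimates, and Section~\ref{S5} proves the main results. Lemmas~\ref{L3.1} and~\ref{L4.1} are proved in Appendix~\ref{AppA}, and Proposition~\ref{P5.1} in Appendix~\ref{AppB}.

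\subsection{Notation}
For a vector $x$ we put $\abs x=\sum_j\abs{x_j}$. Inequalities, positive parts and minima of vectors are taken coordinatewise. The unit vectors are $e_j$, and $e=\sum_je_j$. Functions on $\RR_+$ are extended by zero to $\RR$, the symbol $*$ denotes convolution on $\RR$, and $\varphi_h\df h^{-1}\Ind_{[0,h)}$. The norm $\norm\cdot_{BV}$ is the total variation on $\RR$. The letter $C$ denotes a finite constant that may change from line to line.

\section{Multiclass many-server networks with service interruptions}\label{S2}

\subsection{The model and assumptions}
The $n^{\rm th}$ system has $J$ stations, and station $j$ has $N^n_j$ servers. There are finitely many arrival streams $i$ and finitely many classes $k$. Class $k$ is served at station $j(k)$. While waiting, it pays $c_k>0$ per unit time and abandons at rate $\theta_k\ge0$. It is called \emph{impatient} if $\theta_k>0$.

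The amount of service that a customer has received is its \emph{age}. A customer of stream $i$ carries a \emph{record} $\omega$ with law $P_i$ on a Polish space, and $E_i$ denotes the corresponding expectation. Records are independent of each other and of the arrivals. The space has a filtration $(\cH_a)_{a\ge0}$ satisfying the usual conditions, and $\cH_a$ is what the scheduler learns by serving the customer up to age $a$. The record determines a stopping time $S\in(0,\infty)$, the \emph{size}, after which nothing more is revealed. It also determines a right-continuous adapted class process $k(a)$, $0\le a<S$. We put
\begin{equation*}
r(a)\df e_{j(k(a))}\,\Ind_{[0,S)}(a)\,.
\end{equation*}
If $\cH_a$ is generated by the class process, then service times are unknown. If $\cH_0$ contains the whole record, they are known on arrival. Size estimates, including estimates revised during service, lie in between.

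\begin{assumption}\label{A2.1}
Every station serves some class, and every class is visited with positive probability. Moreover, for every $i$:
\begin{enumerate}
\item[(i)] $\int_0^\infty P_i(S>x)^{1/2}\,\D x<\infty$;
\item[(ii)] the expected number of jumps of $r$ in $(a,\infty)$, given $\cH_a$, is bounded by a constant independent of $a$.
\end{enumerate}
\end{assumption}

Part (i) holds if $S$ has a moment of some order greater than two. Part (ii) is automatic for $J=1$. It also holds for routes of bounded length, and for open Markovian routing that is not revealed in advance.

Stream $i$ is a renewal process with interarrival times distributed as $G_i/\lambda^n_i$, where $G_i>0$ has mean one and variance $\varsigma_i^2$. As in \cite{APZ}, all servers are subject to a common environment, with exponential up periods of rate $\gamma^n$ and down periods distributed as $\mathsf d/\vartheta^n$. These primitives are independent. We measure time on the clock that stops during down periods. Thus the customers who arrive in a down period enter as a batch, and neither costs nor abandonments accrue in that period. On this clock the arrival rate of stream $i$ is $\bar\lambda^n_i\df\lambda^n_i(1+\gamma^n\Exp[\mathsf d]/\vartheta^n)$.

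\begin{assumption}\label{A2.2}
Each $G_i$ has bounded mean residual life, and $\Exp[\mathsf d^4]<\infty$. As $n\to\infty$, we have $\lambda^n_i/n\to\lambda_i>0$, $\gamma^n\to\gamma\ge0$, $\vartheta^n/\sqrt n\to\vartheta>0$, and
\begin{equation*}
\beta^n\df\frac1{\sqrt n}\Bigl(N^n-\sum_i\bar\lambda^n_i\,E_i\!\int_0^\infty r(a)\,\D a\Bigr)\to\beta\in\RR^J\,.
\end{equation*}
\end{assumption}

We write $\rho\df\lim_nN^n/n$, a strictly positive vector. We call $\beta$ \emph{stable} if $\beta_j>0$ for every station $j$ that serves no impatient class. The stable vectors form an open convex set.

\subsection{Scheduling policies}
The system starts empty. Customer $\nu$ arrives at time $T_\nu$, and while present it is served at a rate $z_\nu(t)\in[0,1]$ chosen by the scheduler. Thus preemption, server sharing and idling are allowed. Let $a_\nu(t)$ and $k_\nu(t)$ be its age and class. Let $q_\nu(t)\df1-z_\nu(t)$ while it is present, and $q_\nu=z_\nu=0$ otherwise. It leaves when its age reaches $S_\nu$ or when it abandons. The capacity constraint is
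\begin{equation}\label{E2.1}
Z(t)\df\sum_\nu z_\nu(t)\,r_\nu\bigl(a_\nu(t)\bigr)\le N^n\,.
\end{equation}

The \emph{input} consists of the arrivals, the environment and all the records. Let $\cF^n_t$ be generated by the arrivals and the environment up to time $t$, and by the information $\cH_{t-T_\nu}$ on each customer with $T_\nu\le t$. This is what one would observe if nobody waited. Let $\Pi_a$ be a right-continuous version of the conditional law of a record given $\cH_a$.

\begin{definition}\label{D2.1}
A policy is \emph{admissible} if \eqref{E2.1} holds and there is a filtration $(\cG_t)$ with the following properties. The arrivals, environment, rates, classes, abandonments and the laws $\Pi_{a_\nu(t)}(\omega_\nu)$ are adapted to it, and:
\begin{enumerate}
\item[(a)] given $\cF^n_t$, the $\sigma$-field $\cG_t$ is independent of the input;
\item[(b)] given $\cG_t$, the arrivals and all other records, $\omega_\nu$ has law $\Pi_{a_\nu(t)}(\omega_\nu)$;
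\item[(c)] in the filtration generated by $\cG_t$ and the whole input, customers abandon one at a time, and $\nu$ does so with intensity $\theta_{k_\nu(t)}q_\nu(t)$.
\end{enumerate}
\end{definition}

Conditions (a)--(c) hold for every rule that computes the rates from past observations and independent randomization. The value of the ergodic problem is
\begin{equation*}
\varrho^n\df\inf\,\limsup_{T\to\infty}\,\frac1{T\sqrt n}\,\Exp\int_0^T\sum_\nu c_{k_\nu(t)}q_\nu(t)\,\D t\,,
\end{equation*}
where the infimum is over all admissible policies.

\section{Diffusion-scaled input and control problems}\label{S3}

\subsection{The limiting input}
Let $f=(f_i)$ be a family of functions of an arrival time $s$ and a record, and let $\bar f_i(s)\df E_if_i(s,\cdot)$. Define
\begin{equation*}
\cW^n(f)\df\frac1{\sqrt n}\sum_i\Bigl(\sum_{\nu\text{ in stream }i}f_i(T_\nu,\omega_\nu)-\bar\lambda^n_i\int_0^\infty\bar f_i(s)\,\D s\Bigr)\,.
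\end{equation*}
Its limit is defined, for $f_i\in L^2(\D s\otimes P_i)$, by
\begin{equation*}
\cW(f)\df\sum_i\Bigl(\sqrt{\lambda_i}\,\cW_i^0(f_i-\bar f_i)+\int_\RR\bar f_i(s)\bigl(\sqrt{\lambda_i}\,\varsigma_i\,\D B_i(s)+\lambda_i\,\D\tilde L(s)\bigr)\Bigr)\,.
\end{equation*}
Here $\cW^0_i$ is Gaussian white noise with intensity $\D s\otimes P_i$, $B_i$ is a two-sided Brownian motion, and $\tilde L$ is a compensated two-sided compound Poisson process with rate $\gamma$ and jumps $\mathsf d/\vartheta$. These processes are independent.

Let $\cF_t$ be generated by the $\cW(f)$ for which $f(s,\cdot)$ vanishes when $s>t$ and is $\cH_{t-s}$-measurable when $s\le t$. We write $\Exp_t$ for $\Exp[\,\cdot\mid\cF_t]$. Time shifts preserve the law of $\cW$. By a \emph{stationary process} we mean a measurable version of the shifts $Y_t$ of a function $Y_0$ of $\cW$. It is \emph{adapted} if $Y_0$ is $\cF_0$-measurable. It is \emph{local} if, for some $M$, only the generators of $\cF_0$ with $f$ supported in $s\in(-M,0]$ are needed. Local variables are dense in $L^1(\cF_0)$, and the noises of disjoint arrival intervals are independent. Consequently, for integrable $Y_0$, the map $t\mapsto Y_t$ is continuous in $L^1$, and
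\begin{equation}\label{E3.1}
\Exp_0Y_t\to\Exp Y_0\quad\text{in }L^1\text{ as }t\to\infty\,.
\end{equation}
The \emph{free demand} is the centered stationary adapted process $\xi_t\df\cW\bigl(r(t-\cdot)\bigr)$, with values in $\RR^J$. Its prelimit version is $\xi^n_t\df\cW^n\bigl(r(t-\cdot)\bigr)$.

We call $f$ a \emph{test function} if it is bounded, has bounded support in $s$, the maps $s\mapsto f_i(s,\cdot)\in L^2(P_i)$ have one-sided limits, and the $\bar f_i$ have bounded variation.

\begin{lemma}\label{L3.1}
Grant Assumption~\ref{A2.2}.
\begin{enumerate}
\item[(i)] Take finitely many test functions vanishing for $s\le0$ and shift them by $t\ge0$. Condition on the input that has arrived by time $t$, complete records included. The conditional joint law of the $\cW^n(f)$ converges to that of the $\cW(f)$, and the conditional fourth moments are bounded, uniformly in $t$ and in the conditioning. If $f$ is supported in $(0,1]$, the conditional second moment is at most $C\sum_i\bigl(\sup_sE_if_i(s,\cdot)^2+\norm{\bar f_i}_{BV}^2\bigr)$.
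\item[(ii)] Let $f$ be a test function that is a step function of $s$. Put $f^0(s,\cdot)\df\Ind_{\{s\le0\}}E_i[f(s,\cdot)\mid\cH_{-s}]$, and shift both functions by $t_n\to\infty$. The conditional law of $\cW^n(f-f^0)$ given $\cF^n_{t_n}$ converges in probability to the law of $\cW(f-f^0)$. The latter variable is independent of $\cF_0$.
\end{enumerate}
\end{lemma}

\subsection{The control problems}
A \emph{forecast} is a pair $(k,m)$, where
\begin{equation*}
m(s)=E_i\bigl[r(a+s)\mid E\bigr]\,,\qquad s\ge0\,,
\end{equation*}
for some stream $i$, age $a$, and event $E\in\cH_a$ of positive probability on which $k(a)=k$. It is the expected future use of servers by such a customer if it never waits again. By Assumption~\ref{A2.1}, forecasts are integrable and $\norm m_{BV}\le C$.

A \emph{move} consists of a forecast and a duration $h\in(0,\infty)$; we also allow $h=\infty$ if $\theta_k>0$. The move holds the customer for $h$ units of time. Its \emph{effect} on the demand and its \emph{cost} are
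\begin{equation*}
\Delta(s)\df\E^{-\theta_kh}m(s-h)-m(s)\,,\qquad\chi\df c_k\int_0^h\E^{-\theta_ks}\,\D s\,.
\end{equation*}

\begin{definition}
A \emph{price} is a bounded stationary adapted process $p$ with values in $\RR^J_+$ such that, for every move,
\begin{equation}\label{E3.2}
\chi+\Exp_0\int_0^\infty p_s\cdot\Delta(s)\,\D s\ge0\quad\text{a.s.}
\end{equation}
We define $\varrho_*(\beta)\df\sup_p\Exp[p_0\cdot(\xi_0-\beta)]$, the supremum being over all prices.
\end{definition}

A \emph{control} $u$ consists of finitely many moves, indexed by $l$, and of bounded, nonnegative, local stationary processes $u_l$. The process $u_l$ is the scaled rate at which move $l$ is used. The effect, the cost and the \emph{excess} of $u$ are
\begin{equation*}
\cA u\df\sum_l\Delta_l*u_l\,,\qquad\sC(u)\df\sum_l\chi_l\,\Exp u_l(0)\,,\qquad v[u,\beta]\df\bigl\lvert(\xi+\cA u-\beta)^+\bigr\rvert\,.
\end{equation*}

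\begin{theorem}\label{T3.1}
Grant Assumptions~\ref{A2.1} and~\ref{A2.2}, and let $\beta$ be stable. Then
\begin{equation}\label{E3.3}
\varrho_*(\beta)=\lim_{\eta\searrow0}\,\inf\bigl\{\sC(u)\colon\Exp\,v[u,\beta]_0\le\eta\bigr\}\,,
\end{equation}
and $\varrho_*(\beta)\le\liminf_n\varrho^n\le\limsup_n\varrho^n<\infty$.
\end{theorem}

We call station $j$ \emph{flexible} if it serves an impatient class, or if for every $x>1$ there is a forecast with $m_j\ge1-1/x$ on $[0,x]$.

\begin{assumption}\label{A3.1}
One of the following holds.
\begin{enumerate}
\item[(A)] Every station is flexible.
\item[(B)] No class is impatient, and $\norm m_1$ is bounded over all forecasts.
\end{enumerate}
\end{assumption}

Case (A) covers every network with an impatient class at each station. Case (B) covers open multiclass networks with Markovian routing and unknown service times of bounded mean residual life. The main result of the paper is the following.

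\begin{theorem}\label{T3.2}
Grant Assumptions~\ref{A2.1} and~\ref{A2.2}, and let $\beta$ be stable. If $J=1$, or if Assumption~\ref{A3.1} holds, then
\begin{equation*}
\lim_{n\to\infty}\varrho^n=\varrho_*(\beta)\,.
\end{equation*}
For every $\epsilon>0$, some control yields, by the construction of Section~\ref{S5.3}, policies whose limiting cost is at most $\varrho_*(\beta)+\epsilon$.
\end{theorem}

\begin{remark}
For every price and every control,
\begin{equation}\label{E3.4}
\sC(u)-\Exp[p_0\cdot(\xi_0-\beta)]
=\sum_l\Exp\Bigl[u_l(0)\Bigl(\chi_l+\Exp_0\!\int p_s\cdot\Delta_l(s)\,\D s\Bigr)\Bigr]
+\Exp\bigl[p_0\cdot(\beta-\xi_0-(\cA u)_0)\bigr]\,.
\end{equation}
Thus a nearly optimal control delays only those customers who are nearly indifferent to waiting, and it leaves servers idle only when their price is nearly zero. The index of a customer depends on the whole system, through the expected future prices.
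\end{remark}

For one station a forecast has the form $m(s)=\Prob(R>s)$, where $R$ is a residual size. We take $R$ independent of $\cW$.

\begin{corollary}\label{C3.1}
For $J=1$, condition \eqref{E3.2} holds for all moves if and only if, for all forecasts,
\begin{equation}\label{E3.5}
p_0\le c_k+\Exp_0\Bigl[p_R-\theta_k\int_0^Rp_s\,\D s\Bigr]\,.
\end{equation}
In particular, consider the $M/G/n$ queue with unit cost, no abandonment, no interruptions, and $\beta>0$. Its optimal mean queue length, divided by $\sqrt n$, converges to
\begin{equation*}
\sup\bigl\{\Exp[p_0(\xi_0-\beta)]\colon0\le p_0\le1+\Exp_0p_R\ \text{ for all }R\bigr\}\,,
\end{equation*}
where $p$ is bounded, stationary and adapted. For known sizes, $R$ ranges over the constants in $(0,\operatorname{ess\,sup}S)$. For unknown sizes, it ranges over the laws of $S-a$ given $S>a$.
\end{corollary}

\begin{corollary}\label{C3.2}
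Let $J=1$, let $\beta$ be stable, and let some $\varsigma_i>0$. Then $\lim_n\varrho^n=0$ if and only if the mean residual size $\norm m_1$ is unbounded over the forecasts of impatient classes.
\end{corollary}

For example, with unknown lognormal service times and abandonment, the optimal preemptive cost is $o(\sqrt n)$ for every $\beta\in\RR$. Nonpreemptive policies pay at least a positive multiple of $\sqrt n$; see Remark~\ref{R5.1}.

\begin{remark}
We treat linear costs, which the ergodic theorem of \cite{APZ} leaves out, and we do not treat the superlinear costs of that theorem. The policies in \cite{APZ} are work-conserving and do not share servers, and queued customers there keep paying and abandoning during down periods. Our lower bound covers policies without sharing, but the policies we construct use it. For networks outside Assumption~\ref{A3.1} we prove only Theorem~\ref{T3.1}.
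\end{remark}

\section{Ergodic properties}\label{S4}

Assumptions~\ref{A2.1} and~\ref{A2.2} are in force from now on.

\subsection{Preliminaries}
For a nonnegative process $v$ and $\delta>0$, define the \emph{backlog} at drain rate $\delta$, and its long-run mean, by
\begin{equation*}
Y_t\df\sup_{0\le s\le t}\int_s^t(v_y-\delta)\,\D y\,,\qquad
\Gamma_\delta(v)\df\limsup_{T\to\infty}\frac1T\int_0^T\Exp Y_t\,\D t\,.
\end{equation*}
The functional $\Gamma_\delta(v)$ increases with $v$ and decreases with $\delta$, and
\begin{equation}\label{E4.1}
\Gamma_{\delta+\delta'}(v+v')\le\Gamma_\delta(v)+\Gamma_{\delta'}(v')\,.
\end{equation}
If $v$ is stationary, then $\Gamma_\delta(v)=\Exp\sup_{t\ge0}\int_{-t}^0(v_y-\delta)\,\D y$. In that case $\Gamma_\delta(\varphi_h*v)\le\Gamma_\delta(v)$, and $\Gamma_\delta(v)<\infty$ implies $\Exp v_0\le\delta$. A family of processes is \emph{negligible}, as its parameter tends to a limit, if $\Gamma_\delta\to0$ for every $\delta>0$.

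\begin{lemma}\label{L4.1}
Let $M>0$, and let $V_b\df\int_{bM}^{(b+1)M}v_t\,\D t$, $b=0,1,\dots$, be adapted to a filtration $(\mathcal E_b)$. Suppose that $\Exp[V_b\mid\mathcal E_{b-2}]\le\delta M/8$ and $\Exp V_b^2\le\sigma^2$ for all $b$. Then
\begin{equation*}
\frac1T\int_0^T\Exp Y_t\,\D t\le\frac{C\sigma^2}{\delta M}\qquad\forall\,T\ge M\,,
\end{equation*}
where $C$ is an absolute constant.
\end{lemma}

Suppose in particular that $v$ is stationary, that $v_t$ depends only on the arrivals in a window of length $M$ moving with $t$, and that $\Exp v_0\le\delta/8$. Then
\begin{equation}\label{E4.2}
\Gamma_\delta(v)\le\frac C{\delta M}\,\Exp\Bigl(\int_0^Mv_t\,\D t\Bigr)^2\le\frac{CM}\delta\,\Exp v_0^2\,.
\end{equation}

\subsection{Truncation of the demand}
Let $\xi^x_t$ and $\xi^{n,x}_t$ be the contributions to $\xi_t$ and $\xi^n_t$ of the arrivals in $(t-x,t]$. Put
\begin{equation*}
\sigma(x)\df\sum_{\ell\ge0}\max_iP_i(S>x+\ell)^{1/2}\,,
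\end{equation*}
which is finite and tends to $0$ as $x\to\infty$. For a control $u$, let $\cA^Mu$ be obtained by cutting off $\Delta_l$ at $M-a_l$, where $a_l$ is the age in the $l^{\rm th}$ forecast. Define
\begin{equation*}
\zeta\df(\xi+\cA u-\beta)^+\,,\qquad\zeta^M\df(\xi^M+\cA^Mu-\beta)^+\,.
\end{equation*}
The process $\zeta^M$ is local and square integrable, and $\zeta^M_0\to\zeta_0$ in $L^2$.

\begin{lemma}\label{L4.2}
The following hold.
\begin{enumerate}
\item[(i)] We have $\Gamma_{C\sigma(x)}(\abs{\xi-\xi^x})\le C\sigma(x)$ and $\sup_t\norm{\xi_t-\xi^x_t}_{L^2}\le C\sigma(x)$. The same bounds hold for $\xi^n-\xi^{n,x}$, uniformly in $n$.
\item[(ii)] The process $\abs{\xi-\varphi_h*\xi}$ is negligible as $h\to0$.
\item[(iii)] The process $\abs{\zeta-\zeta^M}$ is negligible as $M\to\infty$. For fixed $M$, the process $\abs{\zeta^M-\zeta^M\wedge Be}$ is negligible as $B\to\infty$. If $\Exp\abs{\zeta_0}\le\delta/32$, then $\Gamma_\delta(\abs\zeta)<\infty$.
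\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split the difference into the contributions of the arrivals in $(t-x-\ell-1,t-x-\ell]$, $\ell\ge0$. Let $\sigma_\ell\df\max_iP_i(S>x+\ell)^{1/2}$. By Assumption~\ref{A2.1}, the variation of $E_ir$ on $[x+\ell,\infty)$ is at most $C\sigma_\ell^2$. By Lemma~\ref{L3.1}\,(i), the $\ell^{\rm th}$ piece has second moment at most $C\sigma_\ell^2$, given the input that arrived before its interval. The same bound holds in the limit. Lemma~\ref{L4.1} applies to this piece with $M=1$ and drain rate $C\sigma_\ell$, and gives the bound $C\sigma_\ell$ for all $T\ge1$. Now sum over $\ell$.

For (ii), use
\begin{equation*}
\abs{\xi-\varphi_h*\xi}\le\abs{\xi-\xi^x}+\varphi_h*\abs{\xi-\xi^x}+\abs{\xi^x-\varphi_h*\xi^x}\,.
\end{equation*}
Choose $x$ by (i). The last term tends to $0$ in $L^2$ as $h\to0$, so \eqref{E4.2} applies to it.

For (iii), note that $\abs{\cA u-\cA^Mu}$ is bounded by a constant that tends to $0$. The first claim follows from (i), and the second from \eqref{E4.2}. For the third, choose $M$ such that $\Exp\abs{\zeta^M_0}\le\delta/16$ and $\Gamma_{\delta/2}(\abs{\zeta-\zeta^M})<\infty$, and use \eqref{E4.1} and \eqref{E4.2}.
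\end{proof}

\section{Asymptotic optimality}\label{S5}

For a price $p$ we write $\bar p\df\Exp p_0$ and $\pi\df p-\bar p$.

\subsection{Results concerning the limiting problem}

\begin{lemma}\label{L5.1}
The identity \eqref{E3.3} holds in $[0,\infty]$ for every $\beta$. If $\beta$ is stable, then $\inf_u\Exp\,v[u,\beta]_0=0$.
\end{lemma}

\begin{proof}
By stationarity, $\Exp[p_0\cdot(\cA u)_0]=\sum_l\Exp\bigl[u_l(0)\int p_s\cdot\Delta_l(s)\,\D s\bigr]$. Since local variables are dense, \eqref{E3.2} is equivalent to
\begin{equation}\label{E5.1}
\sC(u)+\Exp[p_0\cdot(\cA u)_0]\ge0\qquad\text{for all controls }u\,.
\end{equation}
Hence $\Exp[p_0\cdot(\xi_0-\beta)]\le\sC(u)+\norm p_\infty\Exp\,v[u,\beta]_0$. This gives the inequality $\le$ in \eqref{E3.3}.

For $K>0$ and $f\in L^1(\cF_0;\RR^J)$, let
\begin{equation*}
\Phi_K(f)\df\inf_u\,\bigl\{\sC(u)+K\,\Exp\abs{(f+(\cA u)_0)^+}\bigr\}\,.
\end{equation*}
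This functional is sublinear, and $0\le\Phi_K(f)\le K\Exp\abs{f^+}$. By the Hahn--Banach theorem, some linear functional dominated by $\Phi_K$ agrees with it at $\xi_0-\beta$. This functional has the form $\Exp[p_0\cdot f]$, with $0\le p_0\le Ke$. Since $\Phi_K(-(\cA u)_0)\le\sC(u)$, the process $p$ satisfies \eqref{E5.1}. Thus $\Phi_K(\xi_0-\beta)\le\varrho_*(\beta)$ for all $K$, and \eqref{E3.3} follows.

The same argument with all $c_k$ replaced by $0$ shows that $\inf_u\Exp\,v[u,\beta]_0=\Exp[p_0\cdot(\xi_0-\beta)]$ for some price $p$ of the problem without costs. For a forecast $(k,m)$, put $V_t\df\Exp_t\int p_{t+s}\cdot m(s)\,\D s\ge0$. Then $V_0\le\E^{-\theta_kh}\Exp_0V_h$ for all $h$. If $\theta_k>0$, then $V=0$, and so $\bar p_{j(k)}=0$. If $\theta_k=0$, the two sides have the same mean, so $V_0=\Exp_0V_h$, and $V$ is constant by \eqref{E3.1}. In both cases
\begin{equation*}
\Exp_0\int_0^\infty\pi_s\cdot m(s)\,\D s=0\,.
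\end{equation*}
The function $m(h+\cdot)$ is a linear combination of forecasts. Applying the last identity to it at time $h$ and subtracting, we obtain $\Exp_0\int_0^h\pi_s\cdot m(s)\,\D s=0$. Dividing by $h$ and letting $h\to0$ gives $\pi_{0,j(k)}=0$. Hence $p$ is constant, and $\Exp[p_0\cdot(\xi_0-\beta)]=-\bar p\cdot\beta\le0$ by stability.
\end{proof}

A small mean excess is not enough for the upper bound, because a rare but long violation of the capacity constraint is expensive. The next result removes this difficulty. It is the only place where Assumption~\ref{A3.1} is used.

\begin{proposition}\label{P5.1}
Grant Assumption~\ref{A3.1}, and let $\varrho_*(\beta)<\infty$. For every $\delta>0$ there is a control $u$ with $\sC(u)\le\varrho_*(\beta)+\delta$ and $\Gamma_\delta(v[u,\beta])\le\delta$.
\end{proposition}

\subsection{The lower bound}

\begin{proposition}\label{P5.2}
We have $\liminf_n\varrho^n\ge\varrho_*(\beta)$.
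\end{proposition}

\begin{proof}
Let $\varrho\df\liminf_n\varrho^n$, which we may assume finite. Along a subsequence, choose policies whose costs converge to $\varrho$. Fix a price $p$. The coordinates with $\bar p_j=0$ vanish almost surely, and we delete these coordinates from all vectors in this proof. Fix a rational $\varepsilon>0$ and a smooth probability density $\psi$ supported in $(\varepsilon,2\varepsilon)$.

\smallskip\noindent\emph{Step 1: the price condition.}
To a forecast $(k,m)$ attach the \emph{mark} $(\tilde c,\kappa)$, where
\begin{equation*}
\tilde c\df c_k-\theta_k\,\bar p\cdot\!\int m\,,\qquad\kappa\df-m*(\psi'+\theta_k\psi)\,.
\end{equation*}
Taking expectations in \eqref{E3.2} gives $\tilde c\ge0$, so that $\theta_k\norm m_1\le C$. Thus the functions $\kappa$ vanish on $(-\infty,\varepsilon]$, are uniformly bounded and uniformly Lipschitz, and satisfy $\norm\kappa_1\le C$. Let $\KK$ be the closure of the set of marks, with locally uniform convergence of $\kappa$. It is a compact metric space, and the same bounds hold on it. We claim that, almost surely,
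\begin{equation}\label{E5.2}
\tilde c+\int\Exp_0[\pi_t]\cdot\kappa(t-s)\,\D t\ge0\qquad\forall\,s\in[-\varepsilon,0]\,,\ \forall\,(\tilde c,\kappa)\in\KK\,.
\end{equation}

For a forecast, let $g(y)\df\Exp_0\int p_{y+t}\cdot m(t)\,\D t$. Condition \eqref{E3.2} at time $y\ge0$, projected on $\cF_0$, shows that $g'-\theta_kg+c_k\ge0$ on $(0,\infty)$ in the sense of distributions. Test this against $\psi(\cdot-s)$, and use $\int\kappa=-\theta_k\int m$. This gives the inequality in \eqref{E5.2} for the mark of a forecast.

For $E\in\cF_0$, the bounded function $t\mapsto\Exp[\Ind_E\pi_t]$ tends to $0$ as $t\to\infty$, by \eqref{E3.1}. So the inequality, integrated over $E$, passes to locally uniform limits that are bounded in $L^1$. It therefore holds almost surely for each fixed $s$ and each fixed point of $\KK$. Finally, its left side is continuous in $(\tilde c,\kappa(\cdot-s))\in\RR\times L^1$, and this space is separable. So one null set serves for all, and \eqref{E5.2} is proved.

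\smallskip\noindent\emph{Step 2: a stationary limit.}
For a customer present at time $s$, let $m^s_\nu$ be the mean of $r(a_\nu(s)+\cdot)$ under $\Pi_{a_\nu(s)}(\omega_\nu)$. It is an $L^1$-limit of forecasts of class $k_\nu(s)$. At a fixed age $a$, this is seen by taking for $E$ the event that the class is $k$ and the $L^1$-valued variable $E_i[r(a+\cdot)\mid\cH_a]$ lies in a small ball. It then holds at all ages at once, by right-continuity. Hence the customer has a mark $\mathsf k_\nu(s)\in\KK$. Define nonnegative random measures by
\begin{equation*}
Q^n(\D s,\D\mathsf k)\df\frac1{\sqrt n}\sum_\nu q_\nu(s)\,\delta_{\mathsf k_\nu(s)}(\D\mathsf k)\,\D s\,,\qquad
I^n(\D s)\df\frac{N^n-Z(s)}{\sqrt n}\,\D s\,.
\end{equation*}

Fix $n$. The population is $\sum_\nu(q_\nu+z_\nu)$, so its mean is bounded along some sequence of times $T\to\infty$. For every $K$, the work left at time $T$ is at most $K$ times the population plus $\sum_{T_\nu\le T}S_\nu\Ind_{\{S_\nu>K\}}$. Hence its mean is $o(T)$ along this sequence. By (b) and (c) of Definition~\ref{D2.1}, the expected work removed by abandonment is $\Exp\int_0^T\sum_\nu\theta_{k_\nu(s)}q_\nu(s)\bigl(\int m^s_\nu\bigr)\D s$. All other work that has arrived has been served. Thus we can choose horizons $T_n\to\infty$ such that the expected time averages $\bar Q^n$ and $\bar I^n$ over $[0,T_n]$ satisfy
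\begin{equation*}
\sup_n\bar Q^n(\KK)<\infty\,,\qquad\limsup_n\Bigl(\bar p\cdot\bar I^n+\int\tilde c\,\D\bar Q^n\Bigr)\le\varrho+\bar p\cdot\beta\,.
\end{equation*}
We also take $T_n$ so large that the expected number of arrivals by $T_n$ is at most $CnT_n$.

Restrict $Q^n$ and $I^n$ to $[0,T_n]$, and move the time origin to an independent uniform point of this interval. Any fixed time window then lies inside the interval with probability tending to one, and all estimates below are made on that event. The two random measures have bounded intensities, so they are tight in the vague topology. Take a countable family of step test functions that is dense in $L^2$ and closed under rational shifts. Along a subsequence, the $\cW^n(f)$ for $f$ in this family, together with $Q^n$ and $I^n$, converge in law to $(\cW,Q,I)$. By Lemma~\ref{L3.1}\,(i), any further test functions can be added to the family.

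The limit is invariant under rational shifts, and $(Q,I)$ is invariant under all shifts. Write the intensities as $\D s\,\bar Q(\D\mathsf k)$ and $\bar I\,\D s$. By Fatou's lemma,
\begin{equation}\label{E5.3}
\bar p\cdot\bar I+\int\tilde c\,\D\bar Q\le\varrho+\bar p\cdot\beta\,.
\end{equation}
Let $\Psi$ be a bounded continuous function of the restriction of $Q$ to negative times. Its prelimit version is $\cG_0$-measurable. By Definition~\ref{D2.1}\,(a) and Lemma~\ref{L3.1}\,(ii), for every step test function $f$,
\begin{equation*}
\Exp\bigl[\Psi\,\E^{\mathrm i\cW(f)}\bigr]=\Exp\bigl[\Psi\,\E^{\mathrm i\cW(f^0)}\bigr]\,\Exp\bigl[\E^{\mathrm i\cW(f-f^0)}\bigr]=\Exp\bigl[\Psi\,\Exp_0\E^{\mathrm i\cW(f)}\bigr]\,.
\end{equation*}
Therefore the restriction of $Q$ to negative times is independent of $\cW$ given $\cF_0$.

\smallskip\noindent\emph{Step 3: a balance equation.}
We show that, for every $t$,
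\begin{equation}\label{E5.4}
\Exp\Bigl[\pi_t\cdot\Bigl((\psi*I)_t+(\psi*\xi)_t+\int\kappa(t-s)\,Q(\D s,\D\mathsf k)\Bigr)\Bigr]=0\,.
\end{equation}
Fix $s_0$ with $x\df t-2\varepsilon-s_0>0$. For $s_0\vee T_\nu\le s\le t$, put
\begin{equation*}
G_\nu(s)\df\int_{s_0}^s\psi(t-y)z_\nu(y)r_\nu(a_\nu(y))\,\D y
+\Ind_{\{\nu\text{ present at }s\}}\int_0^\infty\psi(t-s-y)\,r_\nu(a_\nu(s)+y)\,\D y\,.
\end{equation*}
This is the weighted service that $\nu$ would receive if it never waited after time $s$. Thus $\sum_\nu G_\nu(t)=(\psi*Z)(t)$. The function $G_\nu$ is absolutely continuous, except that it loses its second term at an abandonment, and its derivative is
\begin{equation*}
-q_\nu(s)\int_0^\infty\psi'(t-s-y)\,r_\nu(a_\nu(s)+y)\,\D y\,.
\end{equation*}
We sum the increments of the $G_\nu$ over $\nu$ and make three replacements.

First, we replace the abandonment jumps by their compensators. By (c), the error has second moment at most $C\,\Exp\int_{s_0}^t\sum_\nu q_\nu=O(\sqrt n)$.

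Second, in the resulting time integral we replace $r_\nu(a_\nu(s)+\cdot)$ by $m^s_\nu$. The integrand becomes $q_\nu(s)\kappa(t-s)$, where $\kappa$ is taken from the mark $\mathsf k_\nu(s)$. By (b), for each $s$ the errors of different customers are orthogonal, and they are bounded by $Cq_\nu(s)$. So the total error again has second moment $O(\sqrt n)$.

Third, we make the same replacement in $G_\nu(s_0)$, for the customers present at time $s_0$. These terms are bounded by one and vanish unless $S_\nu>x$. By orthogonality, the second moment of the error is at most the expected number of customers present with $S_\nu>x$. Since the time $s_0$ is uniformly distributed, and since $\int z_\nu\le S_\nu$, this number is at most $O(\sqrt n)+n\,\epsilon(x)^2$, where $\epsilon(x)^2\df C\sum_iE_i[S;S>x]$.

For a customer arriving after $s_0$ we have $G_\nu(T_\nu)=(\psi*r_\nu)(t-T_\nu)$. With $f(s,\omega)\df\Ind_{\{s>s_0\}}(\psi*r)(t-s)$, we conclude that
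\begin{equation*}
(\psi*I^n)_t+\cW^n(f)+\int_{s>s_0}\kappa(t-s)\,Q^n(\D s,\D\mathsf k)=X^n+R^n\,,
\end{equation*}
where $X^n$ is $\cG_{s_0}$-measurable and $\limsup_n\Exp\abs{R^n}\le C\epsilon(x)$. The left side converges in law to the corresponding integrable variable $Y_{s_0}$. Along a further subsequence we obtain $Y_{s_0}=X+R$, with $\Exp\abs R\le C\epsilon(x)$. By (a) and Lemma~\ref{L3.1}\,(i), $X$ is independent of the noise of the arrivals after $s_0$.

Let $\pi_t^{s_0}$ be the conditional expectation of $\pi_t$ given that noise. It is bounded and centered, so $\abs{\Exp[\pi^{s_0}_t\cdot Y_{s_0}]}\le C\epsilon(x)$. As $s_0\to-\infty$, we have $\pi^{s_0}_t\to\pi_t$ almost surely, and $Y_{s_0}$ converges in $L^1$ to the bracket in \eqref{E5.4}. This proves \eqref{E5.4}.

\smallskip\noindent\emph{Step 4: conclusion.}
Average \eqref{E5.4} over $t\in(0,\varepsilon]$. Since $\pi\ge-\bar p$ and $I\ge0$, the first term is at least $-\bar p\cdot\bar I$. By invariance under shifts by multiples of $\varepsilon$, the third term equals
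\begin{equation*}
\frac1\varepsilon\,\Exp\int_{(-\varepsilon,0)\times\KK}\Bigl(\int_\RR\pi_t\cdot\kappa(t-s)\,\D t\Bigr)Q(\D s,\D\mathsf k)\,.
\end{equation*}
By the conditional independence in Step~2, we may replace $\pi_t$ here by $\Exp_0\pi_t$. By \eqref{E5.2}, the term is then at least $-\int\tilde c\,\D\bar Q$. Together with \eqref{E5.3}, this gives
\begin{equation*}
\Exp[\pi_0\cdot(\psi*\xi)_0]\le\varrho+\bar p\cdot\beta\,.
\end{equation*}
Letting $\varepsilon\to0$, and recalling that $\xi$ is centered, we obtain $\Exp[p_0\cdot(\xi_0-\beta)]\le\varrho$.
\end{proof}

\subsection{The upper bound}\label{S5.3}
For $\delta\in(0,1]$, put $\alpha\df20\delta/\min_j\rho_j$.

\begin{proposition}\label{P5.3}
Let $u$ be a control, and let $v\df v[u,\beta-\alpha\rho]$. Then
\begin{equation*}
\limsup_{n\to\infty}\varrho^n\le\sC(u)+C_*\bigl(\delta+\Gamma_\delta(v)\bigr)\,,
\end{equation*}
where $C_*$ does not depend on $u$ or $\delta$.
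\end{proposition}

\begin{proof}
We may assume that $\Gamma_\delta(v)<\infty$, so that $\Exp v_0\le\delta$.

\smallskip\noindent\emph{Step 1: the plan.}
The \emph{plan} is a virtual system without capacity constraints, which customer $\nu$ enters at time $s_\nu\df T_\nu/(1+\alpha/\sqrt n)$. Its input satisfies Assumption~\ref{A2.2} with $\beta-\alpha\rho$ in place of $\beta$. In Steps~1 and~2, the symbols $\cW^n$, $\xi^n$ and $\beta^n$ refer to this input.

Let $u_l\le B$, and let all $u_l(0)$ depend only on the arrivals in $(-M_0,0]$. Each $u_l(0)$ can be approximated in $L^1$ by a continuous $[0,B]$-valued function of finitely many variables $\cW(\Ind_{(a,b]}g)$. Here $-M_0\le a<b\le0$, and $g$ is a bounded $\cH_{-b}$-measurable function of the record. (We use that $\cH_{a-}=\cH_a$ for all but countably many $a$.) Let $\tilde u_l(t)$ be this approximation, shifted by $\lfloor Lt\rfloor/L$, where $L$ is a positive integer. The quantity
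\begin{equation*}
\eta\df\max_l\,\sup_t\,\Exp\abs{\tilde u_l(t)-u_l(t)}
\end{equation*}
can be made arbitrarily small. It is fixed in Step~2.

Let move $l$ be given by the stream $i_l$, the age $a_l$, the event $E_l$ and the duration $h_l$. Independently of everything else, label each customer of stream $i_l$ a \emph{candidate} for move $l$ with probability $B/(\sqrt n\,\lambda_{i_l}P_{i_l}(E_l))$. Different labels exclude each other. Define $u^n_l(t)$ in the same way as $\tilde u_l(t)$, using $\cW^n$ in place of $\cW$ and replacing $g(\omega_\nu)$ by its mean for the candidates. This replacement changes each statistic by $O(n^{-1/4})$ in $L^2$.

When a candidate for move $l$ reaches age $a_l$ at time $t$ with its record in $E_l$, it is held for the time $h_l$ with probability $u^n_l(t)/B$. While it is held, it abandons at the rate of its class. Apart from these holds, everybody is served at rate one. Since the other customers never wait in the plan, $u^n_l(t)$ is observable at time $t$. From here on, the labels, coin tosses and planned patience times are counted as part of the input.

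\smallskip\noindent\emph{Step 2: the excess of the plan.}
Let $\tilde Z$ be the vector of busy servers in the plan, and put $v^n\df\abs{(\tilde Z-N^n)^+}/\sqrt n$. Let $\sqrt n\,H^{n,M}_t$ be the change in $\tilde Z(t)$ caused by the holds of the customers who entered in $(t-M,t]$. Then $v^n\le y^n+o^n$, where
\begin{equation*}
y^n\df\bigl\lvert(\xi^{n,M}+H^{n,M}-\beta^n)^+\bigr\rvert\,.
\end{equation*}
The remainder $o^n_t$ is $\abs{\xi^n_t-\xi^{n,M}_t}$ plus $n^{-1/2}$ times the number of candidates with $M\le t-s_\nu<S_\nu+\bar h$, where $\bar h$ is the largest finite $h_l$ (or zero if there is none). The proof of Lemma~\ref{L4.2}\,(i) applies to this count as well, with $\sigma(M-\bar h)$ in place of $\sigma(x)$.

Let $y\df\abs{(\xi^M+\cA^Mu-\beta+\alpha\rho)^+}$, and define $\tilde y$ in the same way with $\tilde u$ in place of $u$. By Lemma~\ref{L4.2} we can fix an integer $M$ such that, for all large $n$,
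\begin{equation}\label{E5.5}
\Gamma_\delta(o^n)\le\delta\,,\quad\sup_t\Exp o^n_t\le\delta\,,\quad\Exp y_0\le2\delta\,,\quad\Gamma_{2\delta}(y)\le\Gamma_\delta(v)+\delta\,.
\end{equation}
The second moments of $v^n_t$ are bounded in $n$ and $t$.

Given the arrivals, the labels and the records of the non-candidates, $u^n$ is fixed and the candidates act independently. A candidate for move $l$ changes $\tilde Z(t)$ by a bounded amount, with conditional mean
\begin{equation*}
P_{i_l}(E_l)\,B^{-1}\,u^n_l(s_\nu+a_l)\,\Delta_l(t-s_\nu-a_l)\,.
\end{equation*}
The counting measure of the entry times of these candidates, divided by $\sqrt n$, converges to $B/P_{i_l}(E_l)$ times Lebesgue measure. Hence $H^{n,M}_t-(\cA^Mu^n)_t\to0$ in probability.

Let $K$ be an integer with $K\ge M+M_0+1$. For an integer $b\ge K$, condition on the input that arrived by time $b-K$. By Lemma~\ref{L3.1}\,(i), the finite-dimensional distributions of $y^n_{b+\cdot}$ converge to those of $\tilde y$, uniformly in $b$ and in the conditioning. The conditional fourth moments of $y^n_t$ are bounded by a constant that does not depend on the approximation $\tilde u$. Time integrals of $y^n$ over bounded intervals therefore also converge, in law and in mean. To see this, truncate $y^n$, and compute the mixed moments of the integrals by dominated convergence.

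Put $V_b\df\int_b^{b+1}y^n$. If $\eta$ is small and $n$ is large, the conditional mean of $V_b$ is at most $3\delta$. After subtraction of their conditional means, the $V_b$ are martingale differences along each residue class modulo $K+1$. By Burkholder's inequality, a sum of $\ell$ consecutive centered terms has fourth moment at most $C\ell^2$.

Discard $y^n$ on $[0,K]$; this initial piece has $\Gamma_\delta=0$. For an integer $b$ and $x\in[2^i,2^{i+1}]$, we have
\begin{equation*}
\int_{b-x}^b(y^n-8\delta)\le\int_{b-2^{i+1}}^by^n-4\delta\,2^{i+1}\,.
\end{equation*}
The right side is at most a centered sum of at most $2^{i+1}$ terms, minus $\delta2^{i+1}$. Its positive part therefore has mean at most $C\delta^{-3}2^{-i}$. So there is a $t_0$, independent of $\tilde u$, such that the values $x>t_0$ contribute at most $\delta$ to the mean backlog at time $b$.

Now fix $\tilde u$ with $\eta$ so small that also $t_0\sup_t\Exp\abs{\tilde y_t-y_t}\le\delta$ and $\eta\sum_l\chi_l\le\delta$. As $n\to\infty$, the values $x\le t_0$ contribute at most $\Gamma_{2\delta}(y)+\delta+o(1)$, uniformly in $b$. The backlog at a time $t$ exceeds that at time $\lceil t\rceil$ by at most $8\delta$. With \eqref{E4.1} and \eqref{E5.5}, we obtain, for all large $n$,
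\begin{equation}\label{E5.6}
\Gamma_{10\delta}(v^n)\le\Gamma_\delta(v)+13\delta\,,\qquad\limsup_{T\to\infty}\frac1T\int_0^T\Exp v^n_s\,\D s\le4\delta\,.
\end{equation}

\smallskip\noindent\emph{Step 3: the policy.}
Put $w(s)\df2v^n_s/(\sqrt n\min_j\rho_j)$. For large $n$ we have $\tilde Z(s)\le(1+w(s))N^n$. Define the lag and the real time by
\begin{equation*}
D(s)\df\sup_{0\le s'\le s}\int_{s'}^s\Bigl(w(y)-\frac\alpha{\sqrt n}\Bigr)\D y\,,\qquad
t(s)\df\Bigl(1+\frac\alpha{\sqrt n}\Bigr)s+D(s)\,.
\end{equation*}
Then $D$ is $2/(\sqrt n\min_j\rho_j)$ times the backlog of $v^n$ at drain rate $10\delta$, and
\begin{equation*}
1+w\le t'\le1+w+\alpha/\sqrt n\quad\text{a.e.}
\end{equation*}

The real system executes the instant $s$ of the plan at time $t(s)$. Customer $\nu$ waits at the entrance until $t(s_\nu)=T_\nu+D(s_\nu)$. From then on it is served at rate $1/t'$ whenever it is served in the plan. The ages in the two systems agree, so the information needed by the plan is available in time. The constraint \eqref{E2.1} holds because $t'\ge1+w$.

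Real customers wait longer than planned, so they abandon more often. An abandonment during a planned hold is passed on to the plan with probability $1/t'$, which gives the planned rate. After any other abandonment, the scheduler keeps a simulated customer in the plan. It draws the unobserved part of the record from its conditional law, and simulates the planned patience time. The policy is admissible, and the plan has the law described in Step~1. The real cost is at most the cost computed as if the simulated customers were real.

\smallskip\noindent\emph{Step 4: the cost.}
Let $X(s)$ be the number of customers in the plan. Since $t(s)\ge s$, the cost up to time $T$ is at most the cost of the planned holds begun by time $T$, plus
\begin{equation}\label{E5.7}
\max_kc_k\,\Bigl(\int_0^T(t'(s)-1)X(s)\,\D s+\sum_{s_\nu\le T}D(s_\nu)\Bigr)\,.
\end{equation}
By Step~2, the planned holds cost at most $\sqrt n\,(\sC(u)+\delta)+o(\sqrt n)$ per unit time. In the rest of the proof, $C$ does not depend on $u$ or $\delta$, whereas the $O(\cdot)$ terms may.

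We have $\abs{\tilde Z}\le Cn+\sqrt n\,v^n$. The number of held customers is $O(\sqrt n)$ in $L^2$, because each hold has bounded or exponential length. Also, $t'-1\le C(\delta+v^n)/\sqrt n$. By \eqref{E5.6}, the integral in \eqref{E5.7} contributes at most $C\delta\sqrt n+O(1)$ per unit time.

For $s_\nu\in(b,b+1]$, we have
\begin{equation*}
D(s_\nu)\le D(b)+\frac C{\sqrt n}\int_b^{b+1}v^n\,,\qquad D(b)\le\int_b^{b+1}D+\frac\alpha{\sqrt n}\,.
\end{equation*}
The number of entries in $(b,b+1]$ has conditional mean at most $Cn$ given the input up to time $b$, which determines $D(b)$. This number is also at most $Cn$ plus a term that is $O(\sqrt n)$ in $L^2$. Hence the sum in \eqref{E5.7} contributes at most $C\sqrt n\,(\Gamma_{10\delta}(v^n)+\delta)+O(1)$ per unit time. Dividing by $\sqrt n$ and using \eqref{E5.6} completes the proof.
\end{proof}

\subsection{Proofs of the main results}

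\begin{proof}[Proof of Theorem~\ref{T3.1}]
The identity \eqref{E3.3} is in Lemma~\ref{L5.1}, and the lower bound is Proposition~\ref{P5.2}. Choose $\delta$ so small that $\beta-\alpha\rho$ is stable. By Lemma~\ref{L5.1}, some control has $\Exp\,v[u,\beta-\alpha\rho]_0\le\delta/32$. Lemma~\ref{L4.2}\,(iii) and Proposition~\ref{P5.3} then give $\limsup_n\varrho^n<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3.2}]
We first check that Assumption~\ref{A3.1} holds when $J=1$. If the station is not flexible, then no class is impatient, and there is an $x>1$ such that $m(x)<1-1/x$ for all forecasts. The function $m(s+\cdot)/m(s)$ is a convex combination of forecasts, so $m(s+x)\le(1-1/x)\,m(s)$. Thus $\norm m_1\le x^2$, and (B) holds.

Every stable vector is the limit of $\beta^n$ for some choice of $N^n$. So, by Theorem~\ref{T3.1}, $\varrho_*$ is finite on the open set of stable vectors. Being a supremum of affine functions, it is convex, and hence continuous on this set. For small $\delta$, Propositions~\ref{P5.1} and~\ref{P5.3} give
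\begin{equation*}
\limsup_n\varrho^n\le\varrho_*(\beta-\alpha\rho)+(1+2C_*)\,\delta\,.
\end{equation*}
Let $\delta\to0$, and use Proposition~\ref{P5.2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3.1}]
Dividing \eqref{E3.2} by $h$ and letting $h\to0$ in $L^1$ gives \eqref{E3.5}. Conversely, apply \eqref{E3.5} at time $y$, multiply by $\E^{-\theta_ky}$, integrate over $y\in(0,h)$, and condition on $\cF_0$. This gives \eqref{E3.2}. For unknown sizes, $\{S>a\}$ is an atom of $\cH_a$. For known sizes, every residual law is a mixture of point masses in $(0,\operatorname{ess\,sup}S]$, and each such point mass is a weak limit of residual laws. Since $x\mapsto\Exp_0p_x$ is continuous in $L^1$, the two sets of constraints are equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3.2}]
Taking expectations in \eqref{E3.5} gives $\theta_k\bar p\,\norm m_1\le c_k$. So, if $\theta_k\norm m_1$ is unbounded, the only price is $p=0$. If it is bounded, then every move satisfies
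\begin{equation*}
\norm\Delta_1\le(1-\E^{-\theta_kh})\norm m_1+h\,\E^{-\theta_kh}\norm m_{BV}\le C\chi\,.
\end{equation*}
Hence $p=\epsilon\Ind_{\{\xi>\beta\}}$ is a price for small $\epsilon>0$. Its value $\epsilon\,\Exp(\xi_0-\beta)^+$ is positive, because $\xi_0$ has a nondegenerate Gaussian component.
\end{proof}

\begin{remark}\label{R5.1}
The proof of Proposition~\ref{P5.2} uses \eqref{E3.2} only for the forecasts of customers who wait. Consider a nonpreemptive policy at one station, with unknown sizes. Only customers of age zero wait, and they have finitely many forecasts. The price $\epsilon\Ind_{\{\xi>\beta\}}$ therefore gives a positive lower bound on the scaled cost, whatever the tail of $S$.
\end{remark}

\appendix

\section{Proofs of Lemmas~\ref{L3.1} and~\ref{L4.1}}\label{AppA}

\begin{proof}[Proof of Lemma~\ref{L3.1}]
Given the past, the streams are delayed renewal processes and the remaining up period is exponential. Bounded mean residual life implies that the delays, measured in units of $1/\lambda^n_i$, have uniformly exponential tails. Let $\hat A^n_i(s)$ be the number of arrivals of stream $i$ in $(t,t+s]$, minus $\bar\lambda^n_is$, divided by $\sqrt n$. The down time accumulated in this interval is $1/\vartheta^n$ times a compound Poisson process.

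By the functional central limit theorem for renewal processes and a random time change \cite{Billingsley}, the $\hat A^n_i$ converge jointly to $\sqrt{\lambda_i}\,\varsigma_iB_i+\lambda_i\tilde L$. This holds along every sequence of times and of pasts. A renewal process $A$ with interarrival law $G_i$ satisfies $\Exp\sup_{s\le x}\abs{A(s)-s}^4\le C(1+x^2)$; see \cite{KT92}. Since $\Exp[\mathsf d^4]<\infty$, the suprema of the $\hat A^n_i$ on bounded intervals have bounded fourth moments.

Write
\begin{equation*}
\cW^n(f)=\sum_i\int\bar f_i\,\D\hat A^n_i+\frac1{\sqrt n}\sum_\nu(f-\bar f)(T_\nu,\omega_\nu)\,.
\end{equation*}
After integration by parts, the first term is bounded by $\sum_i\norm{\bar f_i}_{BV}\sup\abs{\hat A^n_i}$, and it converges by the continuous mapping theorem. Given the arrivals, the second term is a sum of independent, centered, bounded variables. The counting measure of the arrivals of stream $i$, divided by $n$, converges to $\lambda_i\,\D s$, so the conditional covariances converge. Lindeberg's theorem and Rosenthal's inequality now give (i).

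For (ii), split $f-f^0$ at the origin. Given $\cF^n_{t_n}$, the terms of the customers who have already arrived are independent, centered and bounded. By the law of large numbers, their total conditional variance converges in probability to $\sum_i\lambda_i\int_{-\infty}^0E_i(f_i-f_i^0)^2\,\D s$. The part due to later arrivals is conditionally independent of these terms, and it converges by (i). In the limit, the first part is Gaussian and orthogonal to the generators of $\cF_0$, and the second depends only on the arrivals after time $0$. Both are independent of $\cF_0$, and jointly so.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L4.1}]
It suffices to treat the even blocks and the odd blocks separately, each with drain rate $\delta/2$. Consider the even ones. Let $y_b$ be the backlog at the start of block $b$, and let $a\df\delta M/2$. Block $b+1$ has no input, so
\begin{equation*}
y_{b+2}\le(y_b+V_b-a)^+\le(y_b-a/2)^++U\,,\qquad U\df(V_b-a/2)^+\le V_b\wedge\frac{V_b^2}{2a}\,.
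\end{equation*}
The function $f(y)\df y^2+ay$ satisfies $f((y-a/2)^+)\le f(y)-ay$. Therefore
\begin{equation*}
f(y_{b+2})\le f(y_b)-ay_b+2y_bV_b+\tfrac32V_b^2\,.
\end{equation*}
Since $y_b$ is $\mathcal E_{b-2}$-measurable and $\Exp[V_b\mid\mathcal E_{b-2}]\le a/4$, we get
\begin{equation*}
\Exp f(y_{b+2})\le\Exp f(y_b)-\tfrac a2\,\Exp y_b+\tfrac32\sigma^2\,.
\end{equation*}
As $y_0=0$, every initial average of the $\Exp y_b$ is at most $3\sigma^2/a$. During blocks $b$ and $b+1$, the backlog is at most $y_b$ plus the backlog created by block $b$ alone. The time integral of the latter is at most $V_b^2/\delta$. Summing over the blocks proves the lemma.
\end{proof}

\section{Proof of Proposition~\ref{P5.1}}\label{AppB}

By \eqref{E4.1}, it is enough to find a control of cost at most $\varrho_*(\beta)+\delta$ whose excess is bounded by a fixed number of terms, each with $\Gamma_\delta\le\delta$. One then replaces $\delta$ by a fraction of itself. By Lemma~\ref{L4.2}\,(ii), we can fix an arbitrarily small $h>0$ such that
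\begin{equation}\label{EB.1}
\Gamma_\delta(\abs{\xi-\varphi_h*\xi})\le\delta\,.
\end{equation}
By Lemma~\ref{L5.1}, for every $\eta\in(0,\delta\wedge1)$ there is a control $u$ with
\begin{equation}\label{EB.2}
\sC(u)\le\varrho_*(\beta)+\eta\,,\qquad\Exp v_0\le\eta\,,
\end{equation}
where $v=\abs\zeta$ and $\zeta=(\xi+\cA u-\beta)^+$. We have no bound on the size or on the memory of $u$ as $\eta\to0$.

\subsection{Case (A)}
Here the excess can be removed at a linear cost. We claim that there are constants $b\in(0,1]$ and $C_1$ with the following property. For every $\epsilon>0$ and every station $j$, some convex combination of moves has cost at most $C_1$ and an effect $\Delta^j$ satisfying
\begin{equation}\label{EB.3}
\Delta^j\le-\tfrac12\Ind_{[0,b)}\,e_j+g\,e\,,\qquad g\ge0\,,\quad\norm g_1\le C_1\,,\quad\norm g_\infty\le\epsilon\,.
\end{equation}

If $j$ serves an impatient class, take a forecast of that class with infinite duration. Its effect is $-m$, and $m_j\ge1/2$ near $0$ by right-continuity.

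Otherwise, take a forecast with $m_j\ge1-1/x$ on $[0,x]$, where $x\ge2$, and duration one. Its effect is at most $-e_j/2$ on $[0,1)$. Each coordinate of the effect is at most $1/x$ on $[1,x]$, is at most $1$ everywhere, and tends to $0$ at infinity. Its $L^1$ norm is at most $\norm m_{BV}$. Choose $K$ such moves successively, with $x_1\ge K$, and with $x_{l+1}\ge x_l$ so large that the $l^{\rm th}$ effect is at most $1/K$ beyond $x_{l+1}$. At any point at most one of these effects exceeds $1/K$. Their average thus satisfies \eqref{EB.3} with $\norm g_\infty\le2/K$. Adding the functions $g$ of the different stations, we may use the same $g$ for all $j$. This proves the claim.

Fix $h\le b$ as in \eqref{EB.1}, and take $u$ as in \eqref{EB.2}. By Lemma~\ref{L4.2}\,(iii), there is a bounded local process $w\ge0$, with values in $\RR^J$, such that $\Exp\abs{w_0}\le2\eta$ and $\Gamma_\delta(\abs{\zeta-w})\le\delta$. Let $u'$ consist of $\varphi_h*u$ together with the combinations in \eqref{EB.3}, the $j^{\rm th}$ being used at rate $2w_j/h$. Then
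\begin{equation*}
\sC(u')\le\varrho_*(\beta)+\eta+4C_1\eta/h\,,
\end{equation*}
and, by \eqref{EB.3},
\begin{equation*}
v[u',\beta]\le\abs{\xi-\varphi_h*\xi}+\varphi_h*\abs{\zeta-w}+g'*w'\,,\qquad g'\df\frac g{C_1}\,,\quad w'\df\frac{2JC_1}h\,\abs w\,.
\end{equation*}
Choose $\eta$ so small that $\sC(u')\le\varrho_*(\beta)+\delta$ and $\Exp w'_0\le\delta/8$. This fixes $u$ and $w$. It remains to choose $\epsilon$.

Since $\norm{g'}_1\le1$, Jensen's inequality gives, for every $t_0$,
\begin{equation*}
\Gamma_\delta(g'*w')\le t_0\,\Exp\bigl((g'*w')_0-\delta\bigr)^++\Exp\sup_{t>t_0}\Bigl(\int_{-t}^0(w'-\delta)\Bigr)^+\,.
\end{equation*}
By \eqref{E4.2}, $\Gamma_\delta(w')<\infty$. So the second term tends to $0$ as $t_0\to\infty$, by the law of large numbers and dominated convergence. It does not depend on $g$. Let $M$ be the memory of $w'$. The variable $(g'*w')_0$ has mean at most $\delta/8$ and variance at most $2M\norm{w'}_\infty^2\norm{g'}_\infty$. So, for fixed $t_0$, the first term tends to $0$ with $\epsilon$. Thus $\Gamma_\delta(g'*w')\le\delta$ for small $\epsilon$, which settles case (A).

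\subsection{Case (B)}
Here we restart the control periodically, with a period chosen so that the restarts are cheap. The constants $C$ below do not depend on $u$, $\eta$ or the period.

\smallskip\noindent\emph{Step 1: the workload.}
For a forecast put $F\df\abs m$, and let $\dot m$ be the derivative measure of $m$, including the atom at $0$. The function $m(s+\cdot)/F(s)$ is a convex combination of forecasts. Since $\norm m_1\le C$, Markov's inequality and iteration give
\begin{equation}\label{EB.4}
F(s+x)\le C\E^{-x/C}F(s)\,,\qquad\abs{\dot m}\bigl((s,\infty)\bigr)\le CF(s)\qquad(s,x\ge0)\,.
\end{equation}
Take $u$ as in \eqref{EB.2}, and let $q_l\df\Ind_{[0,h_l)}*u_l$. Then
\begin{equation*}
\sC(u)=\sum_lc_{k_l}\Exp q_l(0)\,,\qquad\cA u=\cB q\df-\sum_l\dot m_l*q_l\,.
\end{equation*}
The process $W\df\sum_lF_l*q_l$ is the analogue of Harrison's workload \cite{Harrison88}. It is Lipschitz, and
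\begin{equation}\label{EB.5}
\Exp W_0\le C\,,\qquad W'=-e\cdot\cB q\ge-v-\abs{\xi-\beta}\,.
\end{equation}

For $T\ge1$, put $A\df\int_0^T\abs{\xi_t-\beta}\,\D t$. Split $\xi$ into pieces as in the proof of Lemma~\ref{L4.2}\,(i). The pieces are $1$-dependent, and their $L^4$ norms are summable because $\Exp[\mathsf d^4]<\infty$. Hence $A\le\Lambda T/2+A'$, for a constant $\Lambda$ and a variable with $\norm{A'}_{L^4}\le C\sqrt T$. It follows that
\begin{equation}\label{EB.6}
\Exp[A^2;A>\Lambda T]\le C\,.
\end{equation}

\smallskip\noindent\emph{Step 2: one period.}
Define
\begin{equation*}
\tau\df T\wedge\inf\Bigl\{t\ge0\colon W_t\ge(\Lambda+2)T\ \text{ or }\int_0^tv\ge1\Bigr\}\,,\qquad\tilde q\df q\,\Ind_{[0,\tau)}\,.
\end{equation*}
Suppose that $\tau<T$, $A\le\Lambda T$ and $\int_0^Tv<1$. Then $W_T\ge T$, by \eqref{EB.5}. Hence, by \eqref{EB.6},
\begin{equation}\label{EB.7}
T^2\,\Prob(\tau<T)\le C+\eta T^3+\Exp(W_0\wedge T)^2\,.
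\end{equation}

For all $t$ we have
\begin{equation}\label{EB.8}
\bigl\lvert\bigl((\xi_t-\beta)\Ind_{[0,T)}(t)+(\cB\tilde q)_t\bigr)^+\bigr\rvert\le E_t\,,
\end{equation}
where $E_t=0$ for $t<0$, and
\begin{equation*}
E_t\df\begin{cases}
v_t+\sum_l\bigl(\abs{\dot m_l}*(q_l\Ind_{(-\infty,0)})\bigr)_t\,,&0\le t<\tau\,,\\[3pt]
\abs{\xi_t-\beta}\,\Ind_{[0,T)}(t)+\sum_l\bigl(\abs{\dot m_l}*\tilde q_l\bigr)_t\,,&t\ge\tau\,.
\end{cases}
\end{equation*}
By \eqref{EB.4}, the two convolution terms contribute at most $CW_0$ and $CW_\tau$ to $V\df\int E_t\,\D t$. They are absent if $\tau=0$, and otherwise $W_0$ and $W_\tau$ are at most $(\Lambda+2)T$. Thus
\begin{equation*}
V\le1+C(W_0\wedge T)+C(W_T\wedge T)+(A+CT)\Ind_{\{\tau<T\}}\,.
\end{equation*}
By \eqref{EB.6} and \eqref{EB.7}, and by \eqref{EB.4} for the second inequality,
\begin{equation}\label{EB.9}
\Exp V^2\le C\bigl(1+\eta T^3+\Exp(W_0\wedge T)^2\bigr)\,,\qquad\int_y^\infty E_t\,\D t\le CT\E^{-(y-T)/C}\quad(y\ge T)\,.
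\end{equation}

For every $w\ge0$ we have $\sum_{i\ge0}2^{-i}(w\wedge2^i)^2\le4w$. Let $K$ be a large integer, and take $\eta=2^{-6K}$. Since $\Exp W_0\le C$, some $T\in\{2^{K+1},\dots,2^{2K}\}$ satisfies $\Exp(W_0\wedge T)^2\le CT/K$. For this $T$,
\begin{equation}\label{EB.10}
\Exp V^2\le CT/K\,.
\end{equation}

\smallskip\noindent\emph{Step 3: averaging.}
Let $\hat q$ and $\hat E$ be the conditional expectations of $\tilde q$ and $E$, given the noise of the arrivals in $(0,T]$. For $t\in[0,T)$, the variable $\hat q(t)$ is $\cF_t$-measurable and depends only on the arrivals in $(0,t]$. The conditional expectation of $\xi_t$ is $\xi^t_t$. By Jensen's inequality, \eqref{EB.8}--\eqref{EB.10} are preserved under this conditioning.

Let $\Theta_y$ denote the shift of the noise by $y$, and put
\begin{equation*}
q^*(t)\df\frac1T\int_0^T\hat q(x)\circ\Theta_{t-x}\,\D x\,,\qquad
E^*_t\df\frac1T\int_0^\infty\hat E_x\circ\Theta_{t-x}\,\D x\,,\qquad
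\bar\xi\df\frac1T\int_0^T\xi^x\,\D x\,.
\end{equation*}
The process $q^*$ is stationary, bounded and local, and $\Exp q^*(0)\le\Exp q(0)$. Integrating the shifts of \eqref{EB.8} gives
\begin{equation*}
\abs{(\bar\xi-\beta+\cB q^*)^+}\le E^*\,.
\end{equation*}
Let $u'$ use the forecasts of $u$, all with the duration $h$ from \eqref{EB.1}, at the rates $q^*_l/h$. Then $\cA u'=\varphi_h*\cB q^*$ and $\sC(u')\le\sC(u)$. Moreover,
\begin{equation*}
v[u',\beta]\le\abs{\xi-\varphi_h*\xi}+\varphi_h*\abs{\xi-\bar\xi}+\varphi_h*E^*\,.
\end{equation*}
It remains to show that $\abs{\xi-\bar\xi}$ and $E^*$ are negligible as $K\to\infty$.

For the first process, average Lemma~\ref{L4.2}\,(i) over $x\in[0,T]$, and use that $T^{-1}\int_0^T\sigma(x)\,\D x\to0$.

For the second, split the integral defining $E^*$ at $x=2T$. The part with $x\le2T$ depends only on the arrivals in $(t-2T,t+T]$. Its mean is at most $\Exp V/T$, which tends to $0$, and its integral over $[0,3T]$ has $L^2$ norm at most $5\norm V_{L^2}$. By \eqref{E4.2} and \eqref{EB.10}, its $\Gamma_\delta$ is at most $C/(\delta K)$. By \eqref{EB.9}, the part with $x>2T$ has integral at most $C\E^{-T/C}$ over every interval of length one. Its $\Gamma_\delta$ is therefore at most $C\E^{-T/C}$ for large $K$. This settles case (B), and completes the proof of Proposition~\ref{P5.1}. \qed

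\end{document}
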